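\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\II}{\mathcal I}
\newcommand{\CC}{\mathcal C}
\newcommand{\PP}{\mathcal P}
\newcommand{\nn}{\mathbf n}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\pc}{\partial_c}
\newcommand{\pe}{\partial_e}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
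\numberwithin{equation}{section}

\title[Reflecting Brownian motion and a Federer-type criterion]{Reflecting Brownian motion, semimartingales\\ and a Federer-type criterion in arbitrary bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the bounded Euclidean domains in which reflecting Brownian motion is a semimartingale. The criterion concerns the conductance boundary, obtained from Federer's essential boundary by replacing volume with electrical conductance. The process is a semimartingale if and only if this set has finite $(n-1)$-dimensional measure outside sets of arbitrarily small capacity. It is a quasimartingale if and only if the whole set has finite measure, which identifies the strong Caccioppoli sets of Chen, Fitzsimmons and Williams. We also show that the drift, whenever it has bounded variation, is a normal reflection on a rectifiable set.
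\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is reflecting Brownian motion $X$ in a bounded domain $D\subset\R^n$, $n\ge2$, with no regularity assumed of the boundary. By this we mean the stationary continuous process in $\overline D$ associated with the Dirichlet form $\frac12\int_D|\nabla u|^2$ on the whole of $W^{1,2}(D)$. When $D$ is smooth, $X$ solves the Skorokhod equation
\begin{equation}\label{eq:classical}
X_t=X_0+B_t+\frac12\int_0^t\nu(X_s)\dd L_s,
\end{equation}
where $B$ is a Brownian motion, $\nu$ is the inner normal and $L$ is the local time associated with the surface measure. We answer the following two questions. How large may the boundary be if $X$ is to be a semimartingale? And if $X$ is a semimartingale, must its drift come from a normal vector and a surface measure as in \eqref{eq:classical}?

Sufficient conditions were found in the early 1990s. Bass and Hsu \cite{BH} proved \eqref{eq:classical} in Lipschitz domains. Williams and Zheng \cite{WZ} and Chen \cite{Chen} obtained semimartingale decompositions by approximating $D$ from inside. Chen's result covers all domains whose boundary has finite lower Minkowski content. The following analytic criterion was proved in \cite{CFW}.

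\begin{theorem}[Chen, Fitzsimmons and Williams]\label{thm:CFW}
The process $X$ is a quasimartingale on each compact time interval if and only if $D$ is a \emph{strong Caccioppoli set}, that is, there is $C$ such that
\begin{equation}\label{eq:sc}
\Big|\int_D\nabla v\dd x\Big|\le C\|v\|_\infty\qquad\text{for all }v\in W^{1,2}(D)\cap L^\infty(D).
\end{equation}
\end{theorem}

Fukushima \cite{F99} showed that a localized form of \eqref{eq:sc} characterizes the semimartingale property, see Theorem \ref{thm:Fuk}. Both criteria involve all Sobolev functions on $D$, and they produce the drift as an abstract measure on an ideal boundary.

If $C^\infty(\R^n)$ is dense in $W^{1,2}(D)$, then \eqref{eq:sc} says that $D$ has finite perimeter, and two classical theorems turn this into geometry. By Federer's criterion, it means that the essential boundary $\pe D$ has finite $\HH^{n-1}$-measure. By De Giorgi's structure theorem, the drift is then a normal reflection; compare \cite{F99}. For a general domain neither theorem applies. The essential boundary ignores cracks on which the process is reflected (Example \ref{ex:koch}). The topological boundary, on the other hand, may contain sets of infinite area which do not reflect at all (Example \ref{ex:sieve}). To our knowledge, no necessary and sufficient condition on the size of the boundary has been available in general, and the drift has not been identified.

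The appropriate boundary lies between these two. Let $\kappa(x,r)\in[0,1]$ be the least conductance through $D$ between two opposite faces of the cube with center $x$ and side $r$, divided by the conductance of the full cube. We define the \emph{conductance boundary} by
\[
\pc D:=\Big\{x\in\R^n:\ \limsup_{r\to0}\frac{|D\cap B(x,r)|}{r^n}>0\ \text{ and }\ \liminf_{r\to0}\kappa(x,r)<1\Big\}.
\]
With the volume fraction of $D$ in place of $\kappa$, this would be $\pe D$. Section \ref{sec:cond} contains the precise definitions of $\kappa$, of the capacity $\capa_D$ relative to $W^{1,2}(D)$, and of Mosco convergence. Our main result is the following.

\begin{theorem}\label{thm:semi}
The process $X$ is a semimartingale if and only if for every $\eps>0$ there is a set $Z\subset\R^n$ with
\begin{equation}\label{eq:crit}
\capa_D(Z)<\eps\qquad\text{and}\qquad\HH^{n-1}(\pc D\setminus Z)<\infty.
\end{equation}
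\end{theorem}

The direction of reflection on a crack depends on the side from which it is hit. The Skorokhod equation is therefore written in terms of the usual strong Markov lift $X^*$ of $X$ to a compactification $\pi\colon D^*\to\overline D$, recalled in Section \ref{sec:rbm}.

\begin{theorem}\label{thm:skor}
Suppose that $X$ is a semimartingale. Then there is a countably $\HH^{n-1}$-rectifiable set $J\subset\pc D$ such that $\pc D\setminus J$ is the union of an $\HH^{n-1}$-null set and a $\capa_D$-null set, and
\begin{equation}\label{eq:skor}
X_t=X_0+B_t+\frac12\int_0^t\nn(X^*_s)\dd L_s.
\end{equation}
Here $B$ is a Brownian motion and $L$ is a positive continuous additive functional whose Revuz measure $\mu$ satisfies $\pi_\#\mu=\theta\,\HH^{n-1}|_J$ with $\theta\colon J\to\{1,2\}$. For $\mu$-a.e.\ $\xi$, the vector $\nn(\xi)$ is a unit normal to $J$ at $\pi(\xi)$, and it points into a half-space in which $D$ has density one at $\pi(\xi)$.
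\end{theorem}

For the integrable case we label four properties of $D$:
\begin{enumerate}
\item[(QM)] $X$ is a quasimartingale on each compact time interval.
\item[(s-Cac)] $D$ is a strong Caccioppoli set.
\item[(Fin)] $\HH^{n-1}(\pc D)<\infty$.
\item[(App)] $D$ is the Mosco limit of smooth open sets $D_k$ with $\sup_k\HH^{n-1}(\partial D_k)<\infty$.
\end{enumerate}
We also set
\[
\PP(D):=\HH^{n-1}(\pe D)+2\HH^{n-1}(\pc D\setminus\pe D).
\]
The first equivalence below is Theorem \ref{thm:CFW}.

\begin{theorem}\label{thm:quasi}
For every bounded domain $D$,
\[
(\mathrm{QM})\Longleftrightarrow(\text{\rm s-Cac})\Longleftrightarrow(\mathrm{Fin})\Longleftrightarrow(\mathrm{App}).
\]
If these hold, then $\mathbb E[L_t]=t\,\PP(D)/|D|$, and $\PP(D)$ is the minimum of $\liminf_k\HH^{n-1}(\partial D_k)$ among the sequences in $(\mathrm{App})$.
\end{theorem}

In general the sets $D_k$ cannot be chosen to exhaust $D$ from inside, see Example \ref{ex:sieve}. For extension domains, and in particular for uniform domains, Theorem \ref{thm:semi} involves only classical notions. We write $C_{1,2}$ for the usual Sobolev capacity of $W^{1,2}(\R^n)$.

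\begin{corollary}\label{cor:ext}
Let $D$ be a bounded $W^{1,2}$-extension domain. Then $X$ is a semimartingale if and only if for every $\eps>0$ there is an open set $G\subset\R^n$ with $C_{1,2}(G)<\eps$ and $\HH^{n-1}(\pe D\setminus G)<\infty$.
\end{corollary}

The analytic core of the proofs is to decide when the zero extension of a bounded Sobolev function is in $SBV(\R^n)$. No Poincar\'e inequality is available in $D$. We replace it with an inequality in which the conductance deficit appears as an error term (Lemma \ref{lem:poinc}). The error can be absorbed after truncating between two levels. This controls the boundaries of the level sets, to which we apply Lahti's refinement \cite{L20} of Federer's criterion. Zero extensions of $BV$ functions have been studied under hypotheses on the boundary in \cite{CLT} and \cite{L21}, and the latter also argues through level sets. The converse combines the chain rule test for $SBV$ functions of Ambrosio \cite{A95} and Alberti and Mantegazza \cite{AM} with a blow-up. The idea of testing a set by the conductance of rectangles comes from the work of Ahlfors and Beurling \cite{AB} and Hedberg \cite{H} on removability.

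\section{Preliminaries and notations}

Throughout, $D\subset\R^n$ is a bounded domain. We write $W:=W^{1,2}(D)$, with $\|u\|_W^2=\int_D(u^2+|\nabla u|^2)$, and $W_b:=W\cap L^\infty(D)$. Functions $u\in W$ and their gradients $\nabla u$ are always extended by zero to $\R^n$, whereas $Du$ is the distributional derivative in $\R^n$ of the extended function. For a measurable set $F$, we denote by $W_b(F)$ the set of $u\in W_b$ vanishing a.e.\ in $D\setminus F$.

We abbreviate $\HH:=\HH^{n-1}$ and regard it as an outer measure, so the measurability of $\pc D$ is never needed. The open cube with center $x$, side $r$ and edges parallel to the axes is $Q(x,r)$. The mean value of $u$ on a cube $Q$ is $u_Q$.

\subsection{BV functions and sets of finite perimeter}

Our general reference is \cite{AFP}. We write $E^{(t)}$ for the set of points where $E$ has density $t$, and $\pe E:=\R^n\setminus(E^{(0)}\cup E^{(1)})$. For a bounded measurable $u\ge0$, the approximate upper limit is
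\[
u^\vee(x):=\inf\{t>0:\ x\in\{u>t\}^{(0)}\}.
\]
If $A$ is Borel with $\HH(A)<\infty$ and $f\in L^1(\R^n)$, then by \cite[Sections 2.3 and 2.4.3]{EG}
\begin{equation}\label{eq:dens}
\HH(A\cap B(x,r))+\int_{B(x,r)}|f|=o(r^{n-1})\quad\text{as }r\to0,\qquad\text{for $\HH$-a.e. }x\notin A.
\end{equation}

For $u\in BV(\R^n)$ we denote the jump set by $J_u$, the jump by $[u]$, and the singular and Cantor parts of $Du$ by $D^su$ and $D^cu$. The function $u$ has an approximate limit $\HH$-a.e.\ outside $J_u$, and $u\in SBV(\R^n)$ means that $D^cu=0$. If $u\in W\cap BV(\R^n)$, the absolutely continuous part of $Du$ is $\nabla u\dd x$, because the approximate gradient vanishes a.e.\ on $\{u=0\}$.

We call a set \emph{rectifiable} if it is Borel and countably $\HH^{n-1}$-rectifiable. Given such a set $J$ and a Borel unit normal field $\nu_J$, its set of \emph{sides} is
\[
\widehat J:=\{(x,\pm\nu_J(x)):\ x\in J\}.
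\]
Let $\sigma$ be the measure on $\widehat J$ which is $\HH$ on each of the two copies of $J$. The trace $Tu(x,\nu)$ is the approximate limit of $u$ at $x$ from the half-space $\{y:(y-x)\cdot\nu>0\}$. For $u\in BV(\R^n)$ it exists $\sigma$-a.e.\ \cite[Thm.\ 3.77]{AFP}. If $u\in W_b\cap SBV(\R^n)$, $\HH(J_u\setminus J)=0$ and $Tu\in L^1(\sigma)$, then the identity $Du(\R^n)=0$ reads
\begin{equation}\label{eq:GG0}
\int_D\nabla u\dd x=-\int_{\widehat J}Tu(x,\nu)\,\nu\dd\sigma(x,\nu).
\end{equation}

We need two more recent results.

\begin{theorem}[Lahti {\cite[Thm.\ 1.1]{L20}}]\label{thm:Lahti}
There is $\beta=\beta(n)\in(0,1/2]$ with the following property. For a measurable $E\subset\R^n$, let $S(E)$ be the set of points where both $E$ and $\R^n\setminus E$ have lower density at least $\beta$. If $\HH(S(E))<\infty$, then $E$ has finite perimeter.
\end{theorem}

In that case $|D\chi_E|=\HH|_{S(E)}$, since $E^{(1/2)}\subset S(E)\subset\pe E$.

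\begin{theorem}[De Philippis, Fusco and Pratelli {\cite[Thm.\ C]{DFP}}]\label{thm:DFP}
Let $\Omega$ be a ball and let $f\in SBV(\Omega)$ satisfy $\nabla f\in L^2$ and $\HH(J_f)<\infty$. Then there are compact $C^1$ hypersurfaces $M_j\subset\Omega$, possibly with boundary, and functions $g_j\in SBV(\Omega)\cap C^\infty(\Omega\setminus M_j)$ such that $g_j\to f$ in $L^1$, $\nabla g_j\to\nabla f$ in $L^2$ and $\HH(M_j\setminus J_f)\to0$.
\end{theorem}

\subsection{Reflecting Brownian motion}\label{sec:rbm}

The construction goes back to \cite{F67}, and we use the terminology of \cite{FOT}. By the Meyers--Serrin theorem and truncation, there is a countable $\mathbb Q$-algebra $\CC\subset W_b\cap C(D)$ which is dense in $W$ and contains $1$ and the coordinate functions $x_1,\dots,x_n$. Let $D^*$ be the closure of the image of $D$ under $x\mapsto(f(x))_{f\in\CC}\in\R^{\CC}$. This is a compact metrizable space, and $\CC$ extends to a uniformly dense subset of $C(D^*)$. The coordinates extend to a map $\pi\colon D^*\to\overline D$, and we identify $D$ with $\pi^{-1}(D)$.

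With Lebesgue measure on $D$ as the reference measure,
\[
\EE(u,v):=\frac12\int_D\nabla u\cdot\nabla v\dd x,\qquad u,v\in W,
\]
is a regular, strongly local Dirichlet form on $D^*$. Let $(X^*,\mathbb P_\xi)$ be its conservative diffusion, $\Capa$ its capacity, and $\tilde u$ the quasi-continuous version of $u\in W$. \emph{Reflecting Brownian motion} is the process $X:=\pi(X^*)$ under $\mathbb P:=|D|^{-1}\int_D\mathbb P_\xi\dd\xi$. Its law is determined by the Neumann semigroup and so does not depend on $\CC$. The processes $X$ and $X^*$ generate the same completed filtration, since $X^*_t\in D$ a.s.\ for each $t$.

A \emph{nest} is an increasing sequence of closed sets $F_k\subset D^*$ with $\Capa(D^*\setminus F_k)\to0$. Equivalently, $\bigcup_kW_b(F_k)$ is dense in $W$. A Borel measure $\mu$ is \emph{smooth} if it charges no set of zero capacity and is finite on each member of some nest. It is then the Revuz measure of a positive continuous additive functional $L$, and
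\begin{equation}\label{eq:revuz}
\mathbb E[L_t]=t\mu(D^*)/|D|.
\end{equation}
Fukushima's decomposition of the coordinate functions is $X_t=X_0+B_t+N_t$, where $B$ is a standard Brownian motion and $N$ is a continuous additive functional of zero energy. We state the next theorem only for these functions, for which $\EE(x_i,v)=\frac12\int_D\partial_iv$.

\begin{theorem}[Fukushima \cite{F99}, {\cite[Thm.\ 5.4.2]{FOT}}]\label{thm:Fuk}
\leavevmode
\begin{itemize}
\item[i)] The functional $N$ has locally bounded variation $\mathbb P_\xi$-a.s.\ for quasi-every $\xi$ if and only if there are a nest $(F_k)$ and constants $C_k$ such that $|\int_D\nabla v|\le C_k\|v\|_\infty$ for all $v\in W_b(F_k)$.
\item[ii)] Let $\mu$ be a smooth measure which is finite on the members of a nest $(F_k)$, and let $\nn\colon D^*\to\R^n$ be bounded and Borel. If
\begin{equation}\label{eq:GG}
\int_D\nabla v\dd x=-\int_{D^*}\tilde v\,\nn\dd\mu\qquad\text{for all }v\in\bigcup_kW_b(F_k),
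\end{equation}
then $N_t=\frac12\int_0^t\nn(X^*_s)\dd L_s$, where $L$ has Revuz measure $\mu$.
\end{itemize}
\end{theorem}

\begin{remark}\label{rem:qe}
The condition in i) holds as soon as $X$ is a semimartingale under $\mathbb P$. Indeed, $N$ is then a continuous semimartingale with zero quadratic variation, so it has locally bounded variation $\mathbb P$-a.s. The set of starting points from which this fails with positive probability is Borel up to a set of zero capacity. By additivity and the strong Markov property, its compact subsets are $\mathbb P$-a.s.\ never hit. Hence it has zero capacity.
\end{remark}

\subsection{Conductance, capacity and convergence of domains}\label{sec:cond}

\begin{definition}[Conductance]
Let $Q=Q(x,r)$ and $i\in\{1,\dots,n\}$. A function $v\in W^{1,2}(D\cap Q)$ is \emph{$i$-admissible} if, for some $\delta>0$, it equals $0$ a.e.\ where $y_i<x_i-r/2+\delta$ and $1$ a.e.\ where $y_i>x_i+r/2-\delta$. We set
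\[
\kappa(x,r):=r^{2-n}\min_{1\le i\le n}\ \inf\Big\{\int_{D\cap Q}|\nabla v|^2:\ v\text{ is $i$-admissible}\Big\}.
\]
\end{definition}

Truncated affine functions show that $\kappa(x,r)\le r^{-n}|D\cap Q|\le1$. If $Q\subset D$, then $\kappa(x,r)=1$ by the Cauchy--Schwarz inequality on lines. Consequently
\[
\pe D\subset\pc D\subset\partial D\setminus D^{(0)}\qquad\text{and}\qquad\pc D\setminus\pe D\subset D^{(1)}.
\]

\begin{definition}[Capacity relative to $D$]
For $Z\subset\R^n$, let $\capa_D(Z)$ be the infimum of $\|v\|_W^2$ over all $v\in W$ such that $D\cap\{v<1\}$ has density zero at every point of $Z$.
\end{definition}

\begin{definition}[Mosco convergence]
For an open set $U$, let $V(U)\subset L^2(\R^n;\R^{1+n})$ consist of the zero extensions of the pairs $(u,\nabla u)$ with $u\in W^{1,2}(U)$. Open sets $D_k$, contained in a fixed ball, converge to $D$ \emph{in the sense of Mosco} if $\chi_{D_k}\to\chi_D$ in $L^1$ and
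\begin{itemize}
\item[(M1)] every element of $V(D)$ is a strong limit of elements of $V(D_k)$;
\item[(M2)] every weak limit of elements of $V(D_k)$, along any subsequence, belongs to $V(D)$.
\end{itemize}
\end{definition}

This is the standard notion of convergence for the stability of Neumann problems, see for instance \cite{CD}.

It is convenient to restate \eqref{eq:crit} in terms of
\[
\II:=\big\{u\in W_b:\ \HH\big(\pc D\cap\{|u|^\vee>0\}\big)<\infty\big\}.
\]
Note that $uw\in\II$ whenever $u\in W_b$ and $w\in\II$.

\begin{lemma}\label{lem:wk}
Condition \eqref{eq:crit} can be met for every $\eps>0$ if and only if there are $w_k\in\II$ with $0\le w_k\le1$ and $\|1-w_k\|_W\le2^{-k}$.
\end{lemma}

\begin{proof}
Let $Z$ satisfy \eqref{eq:crit}, and let $v$ be a competitor for $\capa_D(Z)$ with $\|v\|_W^2<\eps$. By truncation we may assume $0\le v\le1$. The function $w=(1-v)\chi_D$ has $w^\vee=0$ on $Z$, so $w\in\II$. Conversely, if $w\in\II$ and $0\le w\le1$, the competitor $2(1-w)$ gives
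\begin{equation}\label{eq:capw}
\capa_D(\{w^\vee=0\})\le4\|1-w\|_W^2,
\end{equation}
and we take $Z=\{w^\vee=0\}$.
\end{proof}

\section{Relations between the conductance boundary and SBV functions}

This section is purely analytic. Proposition \ref{prop:fed} shows that the functions in $\II$ belong to $SBV(\R^n)$ and jump only on $\pc D$. Proposition \ref{prop:chain} and Proposition \ref{prop:blow} go in the other direction, from an inequality like \eqref{eq:sc} to a bound on $\pc D$.

We begin with the substitute for the Poincar\'e inequality. The oscillation in it is that of the zero extension over the full cube.

\begin{lemma}\label{lem:poinc}
There is $C_0=C_0(n)$ such that for every $u\in W_b$ and every cube $Q=Q(x,r)$,
\[
\frac1{|Q|}\int_Q|u-u_Q|\le C_0\Big(r^{1-n/2}\|\nabla u\|_{L^2(Q)}+\sqrt{1-\kappa(x,r)}\,\|u\|_\infty\Big).
\]
\end{lemma}

\begin{proof}
By scaling we may assume $x=0$ and $r=1$. Put $\eps=1-\kappa(0,1)$. Let $\varphi\in C_c^\infty(Q)$ and $v=\varphi u$. For $s\in\R$, the function $y_i+\frac12+sv$ is a limit in $W^{1,2}(D\cap Q)$ of $i$-admissible functions. Therefore
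\[
1-\eps\le\int_{D\cap Q}|e_i+s\nabla v|^2\le1+2s\int_D\partial_iv+s^2\|\nabla v\|_2^2\qquad\text{for all }s\in\R,
\]
which gives $|\int_D\partial_iv|\le\sqrt\eps\,\|\nabla v\|_2$. By the product rule and Morrey's embedding,
\begin{align*}
\Big|\int_Qu\,\partial_i\varphi\Big|&\le2\|\varphi\|_\infty\|\nabla u\|_{L^2(Q)}+\sqrt\eps\,\|u\|_\infty\|\nabla\varphi\|_2\\
&\le C\big(\|\nabla u\|_{L^2(Q)}+\sqrt\eps\,\|u\|_\infty\big)\|\varphi\|_{W^{1,n+1}(Q)}.
\end{align*}
By density this holds for all $\varphi\in W_0^{1,n+1}(Q)$.

Let $h=\operatorname{sgn}(u-u_Q)$. By Bogovski\u\i's theorem \cite{B}, there is $\Phi\in W_0^{1,n+1}(Q;\R^n)$, of norm at most $C(n)$, with $\dv\Phi=h-h_Q$. Since $\int_Q|u-u_Q|=\int_Qu\dv\Phi$, it remains to apply the last estimate to the components of $\Phi$.
\end{proof}

\begin{proposition}\label{prop:fed}
If $u\in\II$, then $u\in SBV(\R^n)$, and $J_u\subset\pc D\cap\{|u|^\vee>0\}$ up to an $\HH$-null set.
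\end{proposition}

\begin{proof}
The positive and negative parts of $u$ belong to $\II$, so we may assume $u\ge0$. Let $A$ be a Borel set with $\HH(A)<\infty$ containing $\pc D\cap\{u^\vee>0\}$. Put
\[
G:=\{x:\ \kappa(x,r)\to1\text{ as }r\to0\}\qquad\text{and}\qquad E_t:=\{u>t\},\quad t>0.
\]
At a point of $S(E_t)$ both $u^\vee$ and the upper density of $D$ are positive. Hence
\begin{equation}\label{eq:AG}
S(E_t)\subset\overline D\cap(A\cup G).
\end{equation}

\emph{Step 1.} We claim that for every compact $K\subset\R^n$ there is a Borel function $g$ on $(0,\infty)$ with
\begin{equation}\label{eq:levels}
\HH(S(E_t)\cap G\cap K)\le g(t),\qquad\int_0^\infty g(t)\dd t\le C(n)|K|^{1/2}\|\nabla u\|_2.
\end{equation}
The covering argument is modelled on the proof of Eilenberg's inequality. Let $\omega_n=|B(0,1)|$, $\delta=4^{-n}\omega_n\beta/2$ and $\eps_0=(\delta/(2C_0))^2$. Set
\[
G_k:=\{x\in K:\ \kappa(x,r)\ge1-\eps_0\text{ for all }r\le1/k\}.
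\]
Let $S_{t,k}$ be the set of $x\in G_k$ such that both $E_t$ and its complement occupy at least the fraction $\beta/2$ of $B(x,r)$ for all $r\le1/k$. These sets increase with $k$, and their union contains $S(E_t)\cap G\cap K$.

Fix $k$ and $r\le1/(4k)$. Take a maximal $r$-separated set $\{x_j\}\subset G_k$ and put $Q_j=Q(x_j,4r)$. Consider the possibly empty intervals
\[
I_j:=\{t>0:\ |Q_j\cap E_t|\ge\delta|Q_j|\text{ and }|Q_j\setminus E_t|\ge\delta|Q_j|\}.
\]
If $s<t$ lie in $I_j$, the function $v=\min\{\max\{u-s,0\},t-s\}\in W_b$ takes each of the values $0$ and $t-s$ on at least the fraction $\delta$ of $Q_j$. Lemma \ref{lem:poinc} gives
\[
\delta(t-s)\le C_0(4r)^{1-n/2}\|\nabla u\|_{L^2(Q_j)}+\tfrac\delta2(t-s).
\]
Thus $|I_j|\le Cr^{1-n/2}\|\nabla u\|_{L^2(Q_j)}$.

If $x\in S_{t,k}\cap B(x_j,r)$, then $B(x,r)\subset Q_j$ and so $t\in I_j$. The balls $B(x_j,r)$ cover $G_k$. Hence the Hausdorff premeasure satisfies
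\[
\HH^{n-1}_{2r}(S_{t,k})\le g_{k,r}(t):=\omega_{n-1}r^{n-1}\sum_j\chi_{I_j}(t).
\]
The cubes $Q_j$ have bounded overlap and lie in $K_r:=\{\dist(\cdot,K)\le2\sqrt n\,r\}$. By the Cauchy--Schwarz inequality,
\[
\int_0^\infty g_{k,r}\le C\sum_jr^{n/2}\|\nabla u\|_{L^2(Q_j)}\le C|K_r|^{1/2}\|\nabla u\|_2.
\]
Let $g=\liminf_{k\to\infty}\liminf_{l\to\infty}g_{k,1/l}$. The outer measure $\HH$ is Borel regular, so it is continuous along increasing sequences of arbitrary sets. This gives the first inequality in \eqref{eq:levels}, and Fatou's lemma gives the second.

\emph{Step 2.} Take $K=\overline D$. By \eqref{eq:AG}, \eqref{eq:levels} and Theorem \ref{thm:Lahti}, almost every $E_t$ has finite perimeter, bounded by $\HH(A)+g(t)$. Since $u$ is bounded, the coarea formula gives $u\in BV(\R^n)$.

Next let $K$ be compact and disjoint from $A$, with $|K|=0$. By the coarea formula, \eqref{eq:AG} and \eqref{eq:levels},
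\[
|Du|(K)=\int_0^\infty\HH(S(E_t)\cap K)\dd t=0.
\]
So $D^su$ is concentrated on $A$. The Cantor part vanishes on sets of finite $\HH$-measure \cite[Prop.\ 3.92]{AFP}, and therefore $u\in SBV(\R^n)$.

\emph{Step 3.} Let $x\in J_u$. Then $u^\vee(x)>0$, so $x\notin D^{(0)}$. Moreover, the mean oscillation of $u$ on $Q(x,r)$ does not tend to zero. By \eqref{eq:dens}, $r^{1-n/2}\|\nabla u\|_{L^2(Q(x,r))}\to0$ for $\HH$-a.e.\ $x$. At such a point Lemma \ref{lem:poinc} shows that $x\notin G$, so $x\in\pc D$.
\end{proof}

The proof of the next proposition is a form of the chain rule argument of \cite{A95,AM}.

\begin{proposition}\label{prop:chain}
Let $F$ be measurable, and suppose that $|\int_D\nabla v|\le M\|v\|_\infty$ for all $v\in W_b(F)$. Then $W_b(F)\subset SBV(\R^n)$, and there is a Borel set $A$ with $\HH(A)\le3nM$ such that $\HH(J_u\setminus A)=0$ for all $u\in W_b(F)$.
\end{proposition}

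\begin{proof}
Let $u\in W_b(F)$. Testing the hypothesis with $\varphi u$, where $\varphi\in C_c^\infty(\R^n)$, shows that $Du-\nabla u\dd x$ is a measure of total variation at most $nM\|u\|_\infty$. So $u\in BV(\R^n)$ and $|D^su|(\R^n)\le nM\|u\|_\infty$.

For $\lambda>0$ we apply this bound to $\sin\lambda u$ and $\cos\lambda u-1$, which also belong to $W_b(F)$. The chain rule \cite[Thm.\ 3.96]{AFP} yields
\[
\lambda|D^cu|(\R^n)+\int_{J_u}\big|e^{\mathrm i\lambda[u]}-1\big|\dd\HH\le3nM.
\]
Letting $\lambda\to\infty$ gives $D^cu=0$. For $a\ne0$, the mean of $|e^{\mathrm i\lambda a}-1|$ over $\lambda\in(0,\Lambda)$ tends to $4/\pi$ as $\Lambda\to\infty$. Hence $\HH(J_u)\le3nM$ by Fatou's lemma.

Given $u,v\in W_b(F)$, the subsets of $J_u\cup J_v$ on which $[u]+s[v]=0$ are disjoint for different $s$. So, for all but countably many $s$, we have $J_{u+sv}=J_u\cup J_v$ up to a null set. Choose $u_j\in W_b(F)$ with $\HH(J_{u_j})\to m:=\sup_{u\in W_b(F)}\HH(J_u)$, and let $A=\bigcup_jJ_{u_j}$. Every finite union of jump sets has measure at most $m$. Therefore $\HH(A)=m=\HH(A\cup J_u)$ for every $u\in W_b(F)$.
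\end{proof}

\begin{proposition}\label{prop:blow}
Let $w\in W_b$ be nonnegative and let $A$ be Borel with $\HH(A)<\infty$. Suppose that $uw\in SBV(\R^n)$ and $\HH(J_{uw}\setminus A)=0$ for every $u\in W_b$. Then
\[
\HH\big((\pc D\cap\{w^\vee>0\})\setminus A\big)=0.
\]
\end{proposition}

\begin{proof}
The case $u=1$ shows that $w\in SBV(\R^n)$ and $\HH(J_w\setminus A)=0$. So at $\HH$-a.e.\ $x\in\{w^\vee>0\}\setminus A$, the function $w$ has an approximate limit $a>0$ and \eqref{eq:dens} holds with $f=|\nabla w|^2$. We show that $\kappa(x,r)\to1$ at such a point.

Suppose not. Then there are $\vartheta<1$, an index $i$, numbers $r_j\to0$ and $i$-admissible functions $v_j$ on $D\cap Q(x,r_j)$ with
\begin{equation}\label{eq:vj}
0\le v_j\le1,\qquad r_j^{2-n}\int|\nabla v_j|^2\le\vartheta.
\end{equation}
Let $R:=\{y:\ |y_i|<1,\ |y_l|<\frac12\text{ for }l\ne i\}$. Continuing $v_j$ by the constants $0$ and $1$ beyond the two faces, we obtain a Sobolev function on $D\cap(x+r_jR)$ with the same energy. Put
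\[
z:=\min\{w/a,1\}=\frac{w}{\max\{w,a\}},\qquad g_j(y):=(v_jz)(x+r_jy),\quad y\in R,
\]
where $v_jz=0$ outside $D$.

For $\varphi\in C_c^\infty(x+r_jR)$, the function $\varphi v_jz$ has the form $uw$ with $u\in W_b$. Hence $g_j\in SBV_{\rm loc}(R)$. Since $0\le g_j\le1$, we get from \eqref{eq:dens} and \eqref{eq:vj} that
\[
|D^sg_j|(R)\le r_j^{1-n}\HH(A\cap(x+r_jR))\to0,\qquad\limsup_j\int_R|\nabla g_j|^2\le\vartheta.
\]
A weak$^*$ limit point $g$ of $(g_j)$ in $L^\infty(R)$ therefore belongs to $W^{1,2}(R)$ and satisfies $\int_R|\nabla g|^2\le\vartheta$.

We have $g=0$ where $y_i<-\frac12$. Since $z$ has approximate limit $1$ at $x$, we also have $g=1$ where $y_i>\frac12$. The Cauchy--Schwarz inequality on lines parallel to $e_i$ gives $\int_R|\nabla g|^2\ge1$, a contradiction.
\end{proof}

Finally, we need a convergence property for functions that jump only on a fixed set.

\begin{lemma}\label{lem:trace}
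Let $\HH(A)<\infty$. Suppose that $g_j\in W_b\cap SBV(\R^n)$ satisfy $\HH(J_{g_j}\setminus A)=0$ and $\sum_j(\|g_j\|_1+\|\nabla g_j\|_1)<\infty$. Then $|g_j|^\vee\to0$ $\HH$-a.e.\ on every rectifiable set.
\end{lemma}

\begin{proof}
Almost every line $\ell$ parallel to $e_i$ meets $A$ in a finite set and satisfies $\int_\ell(|g_j|+|\partial_ig_j|)\to0$. By the slicing theorem \cite[Thm.\ 3.108]{AFP}, we may also assume that each $g_j|_\ell$ belongs to $W^{1,1}(\ell\setminus A)$, with derivative $\partial_ig_j$, and that $|g_j|^\vee\le\|g_j\|_{L^\infty(\ell)}$ at every point of $\ell$. On each of the finitely many intervals of $\ell\setminus A$, the space $W^{1,1}$ embeds in $L^\infty$. So $|g_j|^\vee\to0$ everywhere on $\ell$.

Thus the Borel set where convergence fails has null projections on all coordinate hyperplanes. By the area formula, it meets each rectifiable set in an $\HH$-null set.
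\end{proof}

\section{Relations between the conductance boundary and the semimartingale property}

In Section \ref{sec:lift} we transfer the formula \eqref{eq:GG0} to the state space $D^*$. The results stated in the introduction are proved in Section \ref{sec:main}. Section \ref{sec:ex} shows that $\pc D$ cannot be replaced by the essential or by the topological boundary.

\subsection{Lifting argument}\label{sec:lift}

The idea is that taking the trace on one side of a rectifiable set is a multiplicative operation. Each side that Sobolev functions can reach therefore determines a point of $D^*$. Lemma \ref{lem:trace} will show that the resulting surface measure on $D^*$ does not charge sets of zero capacity.

\begin{proposition}\label{prop:lift}
Let $(w_k)$ be as in Lemma \ref{lem:wk}. Then there are a rectifiable set $J\subset\pc D$, a Borel set $\Gamma\subset\widehat J$ and an injective Borel map $\tau\colon\Gamma\to D^*$, with $\pi(\tau(x,\nu))=x$, having the following properties.
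\begin{itemize}
\item[i)] Up to null sets, $J=\pc D\cap\bigcup_k\{w_k^\vee>0\}$ and $\Gamma=\widehat J\cap\bigcup_k\{Tw_k>0\}$. Almost every point of $J$ has at least one side in $\Gamma$, and $T\chi_D=1$ on $\Gamma$.
\item[ii)] The measure $\mu:=\tau_\#(\sigma|_\Gamma)$ charges no set of zero capacity, and $\tilde u\circ\tau=Tu$ holds $\sigma$-a.e.\ on $\Gamma$ for every $u\in W_b$.
\item[iii)] Define $\nn(\tau(x,\nu)):=\nu$, and $\nn:=0$ outside $\tau(\Gamma)$. Then there is a nest $(F_k)$ such that $\mu(F_k)<\infty$ and \eqref{eq:GG} holds. If $w_k=1$ for all $k$, one can take $F_k=D^*$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the sets $J$ and $\Gamma$.} Put $A_k=\pc D\cap\{w_k^\vee>0\}$, so that $\HH(A_k)<\infty$. By Proposition \ref{prop:fed}, for every $u\in W_b$ we have $uw_k\in SBV(\R^n)$ and $\HH(J_{uw_k}\setminus A_k)=0$. Also $\|uw_k\|_1+\|\nabla(uw_k)\|_1\le3\|u\|_W\|w_k\|_W$. Hence, if $u_j,u\in W_b$ and $\sum_j\|u_j-u\|_W<\infty$, Lemma \ref{lem:trace} gives for each $k$
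\begin{equation}\label{eq:conv}
|(u_j-u)w_k|^\vee\to0\qquad\text{$\HH$-a.e.\ on every rectifiable set.}
\end{equation}

Let $J$ be the union of the sets $J_{fw_k}$ over all $f\in\CC$ and all $k$, with a null set removed so that $J\subset\pc D$. Given $u\in W_b$, apply \eqref{eq:conv} on the set $J_{uw_k}\setminus J$ with $u_j\in\CC$. The functions $u_jw_k$ have no jump a.e.\ on this set, and so
\begin{equation}\label{eq:allJ}
\HH(J_{uw_k}\setminus J)=0\qquad\text{for all }u\in W_b.
\end{equation}
Proposition \ref{prop:blow}, with $w=w_k$ and $A=J\cap\{w_k^\vee>0\}$, now gives $\HH(A_k\setminus J)=0$. This proves the description of $J$ in i).

Let $\Gamma$ be the set of sides of $J$ at which some $Tw_k$ exists and is positive. At a point of $J_{fw_k}$ one of the two traces of $fw_k$ is nonzero, so a.e.\ point of $J$ has a side in $\Gamma$. For $u\in W_b$, the trace $Tu=T(uw_k)/Tw_k$ exists a.e.\ on $\{Tw_k>0\}$, and hence a.e.\ on $\Gamma$. In particular $T\chi_D=1$ there. By \eqref{eq:conv},
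\begin{equation}\label{eq:conv2}
\sum_j\|u_j-u\|_W<\infty\quad\Longrightarrow\quad Tu_j\to Tu\quad\sigma\text{-a.e.\ on }\Gamma.
\end{equation}

\emph{Step 2: the map $\tau$.} Remove a null set from $\Gamma$ so that $Tf$ exists everywhere on $\Gamma$ for all $f\in\CC$, and set
\[
\tau(x,\nu):=(Tf(x,\nu))_{f\in\CC}.
\]
Any finite number of these traces can be approximated simultaneously by the values of the functions at a point of $D$. Thus $\tau$ takes values in $D^*$. It is Borel, and $\pi(\tau(x,\nu))=x$. By uniform approximation, $u\circ\tau=Tu$ for all $u\in W\cap C(D^*)$.

Let $J'$ be the set of points of $J$ whose two sides lie in $\Gamma$ and have the same image. Every $f\in\CC$ has equal traces on the two sides of $J'$. By \eqref{eq:conv2}, the same holds a.e.\ on $J'$ for every $u\in W_b$, and in particular for the functions $fw_k$. By the definition of $J$, this forces $\HH(J')=0$. After discarding the sides over $J'$, the map $\tau$ is injective. By the Lusin--Souslin theorem, $\tau(\Gamma)$ and $\nn$ are Borel.

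\emph{Step 3: proof of ii).} Let $K\subset D^*$ be compact with $\Capa(K)=0$. By \cite[Lemma 2.2.7]{FOT}, there are $u_j\in W\cap C(D^*)$ with $u_j\ge1$ on $K$ and $\|u_j\|_W\le2^{-j}$. By \eqref{eq:conv2}, $u_j\to0$ $\mu$-a.e., so $\mu(K)=0$. The measure $\mu$ is $\sigma$-finite and hence inner regular. It therefore charges no set of zero capacity.

Given $u\in W_b$, choose $u_j\in\CC$ with $\sum_j\|u_j-u\|_W<\infty$ and $u_j\to\tilde u$ quasi-everywhere. Then $u_j\to\tilde u$ also $\mu$-a.e., and \eqref{eq:conv2} gives $\tilde u\circ\tau=Tu$.

\emph{Step 4: proof of iii).} We have $\Capa(\{\tilde w_j<\frac12\})\le4\|1-w_j\|_W^2\le4^{1-j}$. Choose open sets $O_j\supset\{\tilde w_j<\frac12\}$ with $\Capa(O_j)\le4^{2-j}$, taking $O_j=\emptyset$ if $w_j=1$. Then $F_k:=D^*\setminus\bigcup_{j\ge k}O_j$ is a nest, and $\tilde w_k\ge\frac12$ on $F_k$. By ii),
\[
\mu(F_k)\le\sigma(\{Tw_k>0\})\le2\HH(A_k)<\infty.
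\]

Let $v\in W_b(F_k)$. Then $v=uw_k$ with $u=v/\max\{w_k,\frac12\}\in W_b$. So $v\in SBV(\R^n)$, and $\HH(J_v\setminus J)=0$ by \eqref{eq:allJ}. Moreover, $Tv$ is bounded and vanishes a.e.\ on $\widehat J\setminus\{Tw_k>0\}$. Now \eqref{eq:GG0} and ii) give
\[
\int_D\nabla v\dd x=-\int_\Gamma Tv(x,\nu)\,\nu\dd\sigma=-\int_{D^*}\tilde v\,\nn\dd\mu.\qedhere
\]
\end{proof}

\subsection{Main propositions}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:semi} and Theorem \ref{thm:skor}]
Suppose that $X$ is a semimartingale. By Remark \ref{rem:qe}, there is a nest $(F_k)$ as in Theorem \ref{thm:Fuk} i). By density and truncation, there are $w_j\in W_b(F_{k_j})$ with $0\le w_j\le1$ and $\|1-w_j\|_W\le2^{-j}$. Since $uw_j\in W_b(F_{k_j})$ for every $u\in W_b$, Proposition \ref{prop:chain} supplies the hypothesis of Proposition \ref{prop:blow} for $w_j$. Hence $w_j\in\II$, and Lemma \ref{lem:wk} gives \eqref{eq:crit}.

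Conversely, suppose that \eqref{eq:crit} can be met for every $\eps$. By Lemma \ref{lem:wk}, Proposition \ref{prop:lift} and Theorem \ref{thm:Fuk} ii), equation \eqref{eq:skor} holds. In particular $X$ is a semimartingale. The assertions about $\mu$ and $\nn$ follow from Proposition \ref{prop:lift} i), with $\theta(x)$ the number of sides of $x$ in $\Gamma$. Up to an $\HH$-null set, $\pc D\setminus J$ lies in $\bigcap_k\{w_k^\vee=0\}$, which is $\capa_D$-null by \eqref{eq:capw}.
\end{proof}

Theorem \ref{thm:quasi} follows from \eqref{eq:revuz} and the next two propositions.

\begin{proposition}\label{prop:quasi}
The properties {\rm(QM)}, {\rm(s-Cac)} and {\rm(Fin)} are equivalent. If they hold, then $\mu(D^*)=\PP(D)$ and \eqref{eq:GG} holds for all $v\in W_b$.
\end{proposition}

\begin{proof}
The implication (QM)$\Rightarrow$(s-Cac) is contained in Theorem \ref{thm:CFW}. If (s-Cac) holds, then Proposition \ref{prop:chain} with $F=D$ and Proposition \ref{prop:blow} with $w=\chi_D$ give (Fin), because $\chi_D^\vee=1$ on $\pc D$.

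Assume (Fin). Then $\chi_D\in\II$, so $D$ has finite perimeter and Proposition \ref{prop:lift} applies with $w_k=1$. Thus \eqref{eq:GG} holds for all $v\in W_b$. Up to null sets, $J=\pc D$ and $\Gamma=\widehat J\cap\{T\chi_D=1\}$. Almost every point of $\pe D$ has exactly one side in $\Gamma$, and almost every point of $\pc D\setminus\pe D\subset D^{(1)}$ has two. So $\mu(D^*)=\PP(D)<\infty$. By \eqref{eq:revuz}, the drift in \eqref{eq:skor} has integrable variation on compact time intervals, which gives (QM).
\end{proof}

\begin{proposition}\label{prop:app}
If smooth open sets $D_k$ converge to $D$ in the sense of Mosco, then $\PP(D)\le\liminf_k\HH(\partial D_k)$. If $\PP(D)<\infty$, there is such a sequence with $\HH(\partial D_k)\to\PP(D)$.
\end{proposition}

\begin{proof}
\emph{Step 1.} We show that for uniformly bounded smooth open sets, (M1) alone implies
\begin{equation}\label{eq:lower}
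\PP(D)\le\liminf_k\HH(\partial D_k\setminus K)\qquad\text{for every compact }K\subset D.
\end{equation}
Let $v\in W^n$ with $\|\,|v|\,\|_\infty<1$, and let $v_k\in W^{1,2}(D_k;\R^n)$ approximate it as in (M1). Choose a $C^1$ map $\Pi\colon\R^n\to B(0,1)$, with bounded derivative, which is the identity near the closed ball of radius $\|\,|v|\,\|_\infty$. Then $\Pi(v_k)\to v$ and $\Pi'(v_k)\nabla v_k\to\nabla v$ in $L^2$. Take $\zeta$ with $0\le\zeta\le1$, $\zeta=0$ on $K$ and $1-\zeta\in C_c^\infty(D)$. By the divergence theorem in $D_k$,
\[
\int_D\dv v=\int_D\dv(\zeta v)=\lim_k\int_{D_k}\dv(\zeta\,\Pi(v_k))\le\liminf_k\HH(\partial D_k\setminus K).
\]
We may assume that the right-hand side is finite. Then (s-Cac) holds, and by Proposition \ref{prop:quasi} the left-hand side equals $-\int\tilde v\cdot\nn\dd\mu$. Since $W\cap C(D^*)$ is uniformly dense in $C(D^*)$, its supremum over $v$ is $\mu(D^*)=\PP(D)$. This proves \eqref{eq:lower}.

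\emph{Step 2.} Assume $\PP(D)<\infty$. Let $f_0=\chi_D$, and let $f_1,f_2,\ldots\in W_b$ be dense in $W$. By Proposition \ref{prop:fed}, these functions are in $SBV(\R^n)$ and jump only on $\pc D$. Fix a ball $\Omega\supset\overline D$, and for each $k$ apply Theorem \ref{thm:DFP} to $f_0,\dots,f_k$. We truncate the approximations of $f_i$ at the essential infimum and supremum of $f_i$ in $\Omega$. We then multiply them by a fixed cut-off function in $C_c^\infty(\Omega)$ equal to $1$ near $\overline D$. Both operations preserve the $L^2$ convergence of the gradients.

We obtain a finite union $M_k$ of compact $C^1$ hypersurfaces, and bounded functions $g_{i,k}$ which are compactly supported in $\Omega$ and locally Lipschitz outside $M_k$. They satisfy $0\le g_{0,k}\le1$ and
\[
\HH(M_k)\le\HH(\pc D)+\tfrac1k,\qquad\|g_{i,k}-f_i\|_2+\|\nabla g_{i,k}-\nabla f_i\|_2\le\tfrac1k\quad(0\le i\le k).
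\]
The Minkowski content of $M_k$ equals $\HH(M_k)$ \cite[3.2.39]{Fed}. So for small enough $\rho>0$, the function
\[
\eta_k:=\min\big\{1,\ \rho^{-1}\max\{\dist(\cdot,M_k)-\rho^2,0\}\big\}
\]
satisfies $\|1-\eta_k\|_1\le1/k$ and $\int|\nabla\eta_k|\le2\HH(M_k)+1/k$.

Put $h_k=\eta_kg_{0,k}$ and $h_k'=\eta_k(1-g_{0,k})$. These Lipschitz functions converge in $L^1_{\rm loc}$ to $\chi_D$ and $1-\chi_D$, and
\[
|\nabla h_k|+|\nabla h_k'|\le|\nabla\eta_k|+2|\nabla g_{0,k}|.
\]
Recall that $\nabla f_0=0$. By lower semicontinuity, $\liminf_k\int|\nabla h_k'|\ge\HH(\pe D)$. It follows that
\[
\limsup_k\int|\nabla h_k|\le2\HH(\pc D)-\HH(\pe D)=\PP(D).
\]

After mollification we may assume $h_k\in C_c^\infty(\Omega\setminus M_k)$. Choose $\delta_k\to0$ with $\|h_k-\chi_D\|_1=o(\delta_k)$. By Sard's theorem and the coarea formula, there are regular values $t_k\in(\delta_k,1-\delta_k)$ such that the smooth open sets $D_k:=\{h_k>t_k\}$ satisfy
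\begin{equation}\label{eq:upper}
\limsup_k\HH(\partial D_k)\le\PP(D),\qquad\chi_{D_k}\to\chi_D\text{ in }L^1.
\end{equation}

\emph{Step 3.} The restrictions $g_{i,k}|_{D_k}$ belong to $W^{1,2}(D_k)$ and verify (M1) for each $f_i$. By density, (M1) holds. Comparing \eqref{eq:lower} with \eqref{eq:upper}, we find that $\HH(\partial D_k)\to\PP(D)$, and that $\HH(\partial D_k\cap K)\to0$ for every compact $K\subset D$.

To check (M2), suppose that $(v_k,\nabla v_k)\in V(D_k)$ converges weakly to $(v,H)$ along a subsequence. The limit vanishes outside $D$, since $|D_k\setminus D|\to0$. Let $\varphi\in C_c^\infty(D)$ have support $K$. Choose $\lambda_k\to\infty$ with $\lambda_k\HH(\partial D_k\cap K)\to0$, and let $\bar v_k$ be the truncation of $v_k$ at $\pm\lambda_k$. Then
\[
\Big|\int_{D_k}(\bar v_k\nabla\varphi+\varphi\nabla\bar v_k)\Big|\le\|\varphi\|_\infty\lambda_k\HH(\partial D_k\cap K)\to0.
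\]
Replacing $\bar v_k$ by $v_k$ changes the integral by $o(1)$, because the pairs are bounded in $L^2$ and $|\{|v_k|>\lambda_k\}|\to0$. Hence $H=\nabla v$ in $D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ext}]
We first show that $\pc D=\pe D$. Suppose that $x\in\pc D\cap D^{(1)}$, and take $R$, $r_j$ and $v_j$ satisfying \eqref{eq:vj}, as in the proof of Proposition \ref{prop:blow}. Let $R'=sR$, where $s\in(\frac12,1)$ and $s^{n-1}>\vartheta$. Choose $\varphi\in C_c^\infty(R)$ with $0\le\varphi\le1$ and $\varphi=1$ on $R'$.

The functions $\varphi((\cdot-x)/r_j)v_j$ have squared $W$-norm at most $Cr_j^{n-2}$. We extend them to $W^{1,2}(\R^n)$, truncate to $[0,1]$ and rescale. This gives a bounded sequence $(g_j)$ in $W^{1,2}(R)$. Let $g$ be its weak limit along a subsequence. Since $x\in D^{(1)}$, the characteristic functions $\chi_j$ of $(D-x)/r_j$ tend to $1$ in measure on $R$. Hence $\chi_j\nabla g_j\rightharpoonup\nabla g$, and $\int_{R'}|\nabla g|^2\le\vartheta$. In $R'$ we have $g=0$ where $y_i<-\frac12$ and $g=1$ where $y_i>\frac12$. So $\int_{R'}|\nabla g|^2\ge s^{n-1}$, a contradiction.

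Restriction of test functions gives $\capa_D\le C_{1,2}$. Conversely, let $Z\subset\pe D$, let $v$ be a competitor for $\capa_D(Z)$, and let $Ev\in W^{1,2}(\R^n)$ be its extension. The set $\{Ev\ge1\}$ has positive upper density at each point of $Z$. Since $C_{1,2}$-quasi-every point is a Lebesgue point of $Ev$, its quasi-continuous representative is at least $1$ quasi-everywhere on $Z$. Thus
\begin{equation}\label{eq:caps}
C_{1,2}(Z)\le C\capa_D(Z)\qquad\text{for }Z\subset\pe D.
\end{equation}
The corollary now follows from Theorem \ref{thm:semi} and the outer regularity of $C_{1,2}$.
\end{proof}

\subsection{Examples}\label{sec:ex}

The three planar domains below all coincide with a disc up to a Lebesgue null set, so the essential boundary of each is a circle. Their reflecting Brownian motions behave in three different ways.

\begin{example}[Not a semimartingale]\label{ex:koch}
Let $U$ be the von Koch snowflake domain, and let $\gamma$ be one of the three closed arcs forming $\partial U$. Let $D$ be a disc containing $\overline U$, with $\gamma$ removed.

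Let $x\in\gamma$ be different from the endpoints, and let $\varphi$ be a smooth cut-off function with small support which equals $1$ near $x$. Then $\varphi\chi_U\in W_b$ has zero gradient near $x$, while its mean oscillation on $Q(x,r)$ does not tend to zero. By Lemma \ref{lem:poinc}, $x\in\pc D$.

The domain $U$ is an extension domain \cite{J}, so \eqref{eq:caps} gives $C_{1,2}(Z)\le C\capa_U(Z)\le C\capa_D(Z)$ for $Z\subset\gamma$. Let $s=\log4/\log3$. The measure $\HH^s|_\gamma$ is Ahlfors regular, and hence belongs to the dual of $W^{1,2}(\R^2)$. It follows that $\HH^s(\gamma\setminus Z)>0$ whenever $\capa_D(Z)$ is small, and then $\HH^1(\pc D\setminus Z)=\infty$. By Theorem \ref{thm:semi}, $X$ is not a semimartingale.
\end{example}

For the other two examples we choose compact sets $C_j\subset[0,1]$ and put
\[
K_j:=\tfrac1j(\{1\}\times C_j),\qquad D:=B(0,2)\setminus\Big(\{0\}\cup\bigcup_{j\ge1}K_j\Big).
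\]
The boundary has finite length outside each disc $B(0,r)$, and $\capa_D(B(0,r))\to0$ as $r\to0$. So $X$ is a semimartingale for every choice of the sets $C_j$.

\begin{example}[A semimartingale which is not a quasimartingale]
Take $C_j=[0,1]$. At an interior point $x$ of a slit $K_j$ we have $\kappa(x,r)=0$ for small $r$. Hence $\HH^1(\pc D)\ge\sum_j1/j=\infty$.
\end{example}

\begin{example}[A quasimartingale not obtainable by exhaustion]\label{ex:sieve}
Let
\[
C:=[0,1]\setminus\bigcup_{k\ge3}\bigcup_{l\in\mathbb Z}\big(l4^{-k},\,l4^{-k}+8^{-k}\big).
\]
This set is compact and nowhere dense, and $|C|\ge3/4$. Enumerate its bounded complementary intervals by $i\ge1$. In the $i$-th one, choose a nondegenerate closed interval $I_{i,j}$ with $|I_{i,j}|\le2^{-i-j}\dist(I_{i,j},C)^2$. Set $C_j:=C\cup\bigcup_iI_{i,j}$.

We claim that if $g\in H^{1/2}(\R)$ vanishes a.e.\ outside $C_j$, then $g=0$ a.e.\ on $C$. Let $k\ge3$, and let $P=[l4^{-k},(l+1)4^{-k}]$ meet $C$. The intervals $I_{i,j}$ meeting $P$ have total length at most $16^{-k}$, so $|P\setminus C_j|\ge8^{-k}/2$. Therefore
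\[
\int_Pg^2=\frac1{|P\setminus C_j|}\int_P\int_{P\setminus C_j}|g(s)-g(t)|^2\dd t\dd s\le2^{1-k}\int_P\int_P\frac{|g(s)-g(t)|^2}{|s-t|^2}\dd t\dd s.
\]
Summing over $P$ and letting $k\to\infty$ proves the claim.

Let $w\ge0$ be smooth, equal to $1$ near $K_j$, and supported away from the rest of $\partial D$. For $u\in W_b$, the function $uw$ is in $W^{1,2}$ on both sides of the line containing $K_j$. Its jump is in $H^{1/2}$ and vanishes outside $K_j$. By the claim and Proposition \ref{prop:blow},
\[
\HH^1(\pc D\cap K_j)\le\sum_i|I_{i,j}|\le2^{-j}.
\]
So (Fin) holds, and $X$ is a quasimartingale.

On the other hand, $\HH^1(\partial D\cap D^{(1)})=\infty$, and $\partial D$ has infinite lower Minkowski content. Moreover, $\HH^1(\partial D_k)\to\infty$ for every increasing sequence of open sets $D_k$ with union $D$. To see this, fix $m$ and numbers $t_j\in(\frac1{j+1},\frac1j)$. For large $k$, the set $D_k$ contains the segments $\{t_j\}\times[0,1]$ for all $j\le m$. Every horizontal segment joining $\{t_j\}\times[0,1]$ to $K_j$ then meets $\partial D_k$, and so $\HH^1(\partial D_k)\ge\frac34\sum_{j\le m}1/j$.
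\end{example}

\end{document}
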